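\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\emb}{\hookrightarrow}

\begin{document}
\title{Cube normalized and higher Ekeland-Hofer capacities\\ of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all cube normalized symplectic capacities of a centrally symmetric convex domain in $\R^{2n}$ agree up to a factor $C(1+\log n)^6$; John's theorem gives the factor $2n$. Up to logarithmic factors, these capacities and all Ekeland-Hofer capacities of index at least $n$ are computed by one linear invariant, the size of the largest symplectic Gaussian that fits in the domain. The main step is an embedding theorem: every convex domain of Gaussian measure at least $9/10$, symmetric or not, contains a symplectic cube of size $1/(C(1+\log n)^2)$.
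\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Cube normalized capacities}

Identify $(\R^{2n},\omega_0=\sum dq_i\wedge dp_i)$ with $\C^n$ by $z_i=q_i+\sqrt{-1}\,p_i$, and let $J$ be the complex structure. Model domains are labelled by areas:
\begin{align*}
P(a_1,\dots,a_n)&=\{\pi|z_i|^2<a_i\ \text{for all }i\},& P^{2n}(a)&=P(a,\dots,a),\\
E(a_1,\dots,a_n)&=\Big\{\sum\pi|z_i|^2/a_i<1\Big\},& B^{2n}(a)&=E(a,\dots,a),\\
N^{2n}(a)&=\{\pi|z_i|^2<a\ \text{for some }i\}.
\end{align*}
The polydisc $P^{2n}(a)$ is the \textsf{cube} of size $a$. We write $U\emb V$ if a composition of linear symplectic maps and Hamiltonian diffeomorphisms of $\R^{2n}$ sends $U$ into $V$.

\begin{definition}[\cite{GPR}]
A \textsf{cube normalized capacity} assigns $c(U)\in[0,\infty]$ to each open $U\subset\R^{2n}$, with the following properties.
\begin{enumerate}
\item[(i)] {\bf Monotonicity}. $c(U)\le c(V)$ if $U$ embeds symplectically into $V$.
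\item[(ii)] {\bf Conformality}. $c(tU)=t^2c(U)$ for $t>0$.
\item[(iii)] {\bf Normalization}. $c(P^{2n}(1))=c(N^{2n}(1))=1$.
\end{enumerate}
\end{definition}

Such capacities exist by \cite{GH}. The smallest one is the \textsf{cube width}, the supremum of the sizes of cubes that embed in $U$. Two related invariants are the Lagrangian capacity $c_{\rm L}$ of Cieliebak and Mohnke \cite{CM} and the growth rate in $k$ of the Ekeland-Hofer capacities $c_k^{\rm EH}$ \cite{EH}.

\textsf{Throughout, $L:=1+\log n$, the letter $C$ denotes a universal constant which may change from line to line, and $g$ denotes a standard Gaussian vector in the Euclidean space at hand.} For a convex set $D$ with $0$ in its interior, $j_D$ is its Minkowski functional. The support function of a set $T$ is $h_T$.

\begin{definition}
The \textsf{Gaussian size} of a bounded convex domain $D\subset\R^{2n}$ containing $0$ is
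\begin{equation}\label{e:hbar}
\hbar(D)=\sup_{S\in\Sp(2n)}\big(\E\,j_D(Sg)\big)^{-2}.
\end{equation}
\end{definition}

Thus $\hbar(D)$ is the largest $t$ for which some Gaussian $\sqrt t\,Sg$ lies in $D$ on average. The definition involves only linear maps.

\subsection{Background and main results}

Viterbo \cite{Vit} compared the ball normalized capacities of convex domains with each other and with the volume. His sharp volume conjecture is false, by Haim-Kislev and Ostrover \cite{HKO}. What remains is to find how such comparisons depend on the dimension. Artstein-Avidan, Milman and Ostrover \cite{AAMO} proved the volume inequality up to a universal constant. Gluskin and Ostrover \cite{GO} showed that, for centrally symmetric domains, an operator norm of $J$ determines $c_1^{\rm EH}$ and the cylindrical capacity up to a factor $4$. Jin and Lu \cite{JL} adapted this linear estimate to coisotropic Hofer-Zehnder capacities.

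These estimates concern the first capacity, and much less is known at the other end of the sequence $c_k^{\rm EH}$. Gutt, Pereira and Ramos \cite{GPR} proved that cube normalized capacities coincide on monotone toric domains, and the cube version of the strong Viterbo conjecture asks the same for convex domains. For a general centrally symmetric convex domain, the best comparison we know of is the factor $2n$ given by John's ellipsoid. The difficulty is to construct large cubes in a domain with no toric or product structure. For products $\Delta\times\Delta^\circ$ of a symmetric convex body and its polar, cubes are supplied by the balls recently found in \cite{OAI}.

\medskip
\noindent 1.2.1. {\bf A formula up to logarithmic factors.}

\begin{theorem}\label{th:main}
Let $D\subset\R^{2n}$ be a centrally symmetric bounded convex domain. Then for some $m\in\{1,\dots,n\}$,
\begin{equation}\label{e:main}
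P^{2n}\Big(\frac{\hbar(D)}{CL^2}\Big)\ \emb\ D\ \emb\ B^{2m}\big(CL^4\,m\,\hbar(D)\big)\times\C^{n-m}.
\end{equation}
\end{theorem}

Since $B^{2m}(ma)\times\C^{n-m}\subset N^{2n}(a)$, we obtain at once:

\begin{corollary}\label{cor:cube}
For $D$ as above, every cube normalized capacity $c$ satisfies
$$
\frac{\hbar(D)}{CL^2}\le c(D)\le CL^4\,\hbar(D).
$$
In particular, any two cube normalized capacities of $D$ differ by a factor of at most $CL^6$.
\end{corollary}

\begin{corollary}\label{cor:EH}
For $D$ as above and every $k\ge n$,
\begin{equation}\label{e:EH}
\frac{k\,\hbar(D)}{CL^2}\le c_k^{\rm EH}(D)\le CL^4\,k\,\hbar(D),
\qquad\text{and}\qquad
\frac{c_k^{\rm EH}(D)}{k}\le CL^6\,c_{\rm L}(D).
\end{equation}
\end{corollary}

The last inequality bounds the Lagrangian capacity from below. Upper bounds for $c_{\rm L}$ by higher capacities come from holomorphic curves; see \cite{CM,Per}.

For Lagrangian products, $\hbar$ reduces to a classical quantity of Banach space theory.

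\begin{corollary}\label{cor:prod}
Let $\Delta\subset\R^n_q$ and $\Lambda\subset\R^n_p$ be centrally symmetric bounded convex domains, and put
$$
\mu=\inf_{T\in{\rm GL}(n)}\E\,j_\Delta(Tg)\cdot\E\,j_\Lambda\big((T^{-1})^{t}g\big).
$$
Then $1/(4\mu)\le\hbar(\Delta\times\Lambda)\le1/\mu$.
\end{corollary}

\noindent 1.2.2. {\bf From Gaussians to symplectic embeddings.}
The first embedding in (\ref{e:main}) comes from a more general statement, which needs no symmetry. For $0<a_1\le\dots\le a_n$ put
$$
\mathcal W(a_1,\dots,a_n)=\Big\{z\ \Big|\ \sum_{i\le k}\pi|z_i|^2/a_i<k\ \text{ for }k=1,\dots,n\Big\}.
$$
This domain contains both $P(a_1,\dots,a_n)$ and $E(a_1,2a_2,\dots,na_n)$.

\begin{theorem}\label{th:gauss}
Let $D\subset\R^{2n}$ be a bounded convex domain containing $0$. Let $0<r_1\le\dots\le r_n$ and $Rz=(r_1z_1,\dots,r_nz_n)$. If $\E\,j_D(Rg)\le1$, then
$$
\mathcal W\Big(\frac{r_1^2}{CL^2},\dots,\frac{r_n^2}{CL^2}\Big)\ \emb\ D.
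$$
\end{theorem}

By Williamson's normal form, every nondegenerate centered Gaussian vector is distributed as $SRg$ for some $S\in\Sp(2n)$ and some such $R$. So the theorem applies to all of them. It turns a statement about most points of a Gaussian into a statement about every point of a polydisc.

\begin{corollary}\label{cor:measure}
Every convex domain in $\R^{2n}$ of standard Gaussian measure at least $9/10$ contains a symplectically embedded cube of size $1/(CL^2)$.
\end{corollary}

A cylinder $B^2(a)\times\C^{n-1}$ with $a$ a large constant shows that this is optimal apart from the factor $L^2$.

Guth \cite{Gu} proved that, up to a dimensional constant, embeddings between polydiscs are governed by two numbers: the smallest factor and the volume. In a symmetric convex domain, one polydisc nearly maximizes both.

\begin{corollary}\label{cor:poly}
Let $D$ be as in Theorem~\ref{th:main}. There is a polydisc $P(a_1,\dots,a_n)\emb D$ with
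$$
\min_i a_i\ge\frac{\hbar(D)}{CL^2}\qquad\text{and}\qquad (a_1\cdots a_n)^{1/n}\ge\frac{\Vol(D)^{1/n}}{CL^4}.
$$
\end{corollary}

\begin{example}\label{ex:cube}
Let $Q=(-1,1)^{2n}$ and $O\in{\rm O}(2n)$. Then $1/(CL)\le\hbar(OQ)\le C/L$, and hence
$$
k/(CL^3)\le c^{\rm EH}_k(OQ)\le CL^3k\qquad\text{for all }k\ge n .
$$
So the high capacities of a cube hardly change under rotation. In contrast, $c_1^{\rm EH}(OQ)$ equals $4$ for $O={\rm id}$ and is at least $\sqrt{n/2}$ for a suitable $O$ \cite{GO}.
\end{example}

\begin{remark}
We do not obtain dimension-free constants. Since $Q$ has cube width $4$, Example~\ref{ex:cube} shows that a formula in terms of $\hbar$ must lose at least a factor $L$. We do not know whether the ratio of two cube normalized capacities is bounded. For a non-symmetric $D\ni0$ our results give only
$$
\hbar(D)/(CL^2)\le c(D)\le CL^4\,\hbar(D-D),
$$
and we do not claim that the two sides are comparable.
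\end{remark}

\begin{remark}
The proof of Theorem~\ref{th:gauss} uses some coordinate planes as a memory. The part of a point that sticks out of $D$ ranges over a set of small entropy, so it can be recorded in few planes. A second Hamiltonian flow reads the record and subtracts that part. The used planes become part of the error, which is then treated with a smaller memory.

The recording Hamiltonian has the form of the lift in symplectic folding \cite{LM,Sch}. The use of small factors to reshape large ones goes back to Guth \cite{Gu}, and Hamiltonians depending on the actions of other factors appear in the work of Buse and Hind \cite{BH}. Pisier's inequality was first applied to capacities by Artstein-Avidan and Ostrover \cite{AAO}. The optimization in Section~\ref{sec:outer} is a symplectic version of the trace duality argument of Lewis and of Figiel and Tomczak-Jaegermann (see \cite{Pis}); the related problem for the mean width is studied in \cite{AK}.
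\end{remark}

\noindent{\bf Outline of the paper.}
Section~\ref{sec:prep} collects the tools. Theorem~\ref{th:gauss} is proved in Section~\ref{sec:inner} and Theorem~\ref{th:main} in Section~\ref{sec:outer}. Section~\ref{sec:cor} proves the corollaries and Example~\ref{ex:cube}. Section~\ref{sec:vit} is a short remark on the coisotropic analogue of Viterbo's conjecture.

\section{Gaussian settings and preparations}\label{sec:prep}

We write $\mathbb B$ for the closed Euclidean unit ball of the space at hand. For a bounded set $T$ put $w(T)=\E\,h_T(g)$. If $K$ is a convex body with $0$ in its interior and $K^\circ$ is its polar, then $w(K^\circ)=\E\,j_K(g)$.

We shall use two elementary facts. First, if $\xi,\xi'$ are centered Gaussian vectors and $f$ is convex, then
\begin{equation}\label{e:contr}
{\rm Cov}(\xi)\le{\rm Cov}(\xi')\quad\Longrightarrow\quad \E f(\xi)\le\E f(\xi').
\end{equation}
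This is Jensen's inequality, because $\xi'$ is distributed as $\xi$ plus an independent centered Gaussian. Second, $\E\max\{0,\langle x,g\rangle\}=|x|/\sqrt{2\pi}$, so
\begin{equation}\label{e:radius}
0\in T\quad\Longrightarrow\quad T\subset\sqrt{2\pi}\,w(T)\,\mathbb B .
\end{equation}

The following results are classical.

\begin{enumerate}
\item[(A)] {\bf Sudakov's inequality} \cite[Theorem 7.4.1]{Ver}. If $\mathcal N$ is a finite set whose points are at mutual distance at least $\eta$, then $\eta\sqrt{\log|\mathcal N|}\le Cw(\mathcal N)$.

\item[(B)] {\bf The Johnson-Lindenstrauss lemma} \cite[Theorem 5.3.1]{Ver}. If $\mathcal N$ is a finite subset of a Euclidean space and $h\ge C\log(|\mathcal N|+1)$, there is a linear map $G$ to $\R^h$ with $|x-x'|\le|Gx-Gx'|\le2|x-x'|$ for all $x,x'\in\mathcal N$.

\item[(C)] {\bf Kirszbraun's theorem} \cite{Kir}. A Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same Lipschitz constant.

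\item[(D)] {\bf The low $M^*$ estimate} \cite[Theorem 9.4.2]{Ver}. If $T\subset\R^k$ is bounded and $F$ is a uniformly distributed subspace of codimension $d\ge1$, then $\E\,{\rm diam}(T\cap F)\le Cw(T)/\sqrt d$.

\item[(E)] {\bf Pisier's inequality} \cite[Theorem 2.5]{Pis}. Let $\|\cdot\|$ be a norm on $\R^N$, let $f:\R^N\to\R^N$ be measurable with $\|f\|\le1$ almost everywhere, and let $A=\E[f(g)\,g^t]$. Then $\E\|Ag\|\le C\log(N+1)$.

\item[(F)] {\bf The $MM^*$ estimate} \cite[Theorem 3.11]{Pis}. For every centrally symmetric convex body $K\subset\R^N$ there is $T\in{\rm GL}(N)$ with $\E\,j_K(Tg)=1$ and $w(T^{-1}K)\le CN\log(N+1)$.
\end{enumerate}

Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$. For $I\subset\{1,\dots,n\}$, $\C^I$ denotes the corresponding coordinate subspace. Our basic symplectic operation is a translation that depends on commuting functions of other variables.

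\begin{lemma}\label{lem:translate}
Let $I,I'$ be disjoint sets of indices. For each $l\in I$ let $f_l$ be one of the functions $q_l$, $p_l$, $|z_l|^2$, and let $f=(f_l)_{l\in I}$. For every smooth $\sigma:\R^I\to\C^{I'}$ there is a Hamiltonian diffeomorphism of $\C^I\times\C^{I'}$ of the form
$$
(\zeta,v)\mapsto\big(\zeta',\,v-\sigma(f(\zeta))\big)\qquad\text{with}\quad f(\zeta')=f(\zeta).
$$
\end{lemma}

\begin{proof}
Write $\sigma=\alpha+\sqrt{-1}\,\beta$ and take $H=\sum_{i\in I'}\big(\beta_i(f)\,q_i-\alpha_i(f)\,p_i\big)$. The functions $f_l$ Poisson commute with each other and with the coordinates of $\C^{I'}$, so they are conserved. Hence $\dot v=-\sigma(f)$ is constant along each trajectory. Each $z_l$ with $l\in I$ is translated or rotated at a rate which is an affine function of time. So the flow is complete, and its time-one map has the stated form.
\end{proof}

No bound on the derivatives of $\sigma$ is required.

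\section{Proof of Theorem~\ref{th:gauss}}\label{sec:inner}

In this section we use the coordinates $u_i=z_i/r_i=x_i+\sqrt{-1}\,y_i$. Norms, balls, polars and Gaussians all refer to these coordinates. The symplectic form is $\sum r_i^2\,dx_i\wedge dy_i$, and Hamilton's equations read
$$
\dot x_i=r_i^{-2}\,\partial H/\partial y_i,\qquad \dot y_i=-r_i^{-2}\,\partial H/\partial x_i .
$$

\subsection{Halving the error}

\begin{lemma}\label{lem:step}
There is a universal constant $C_1\ge1$ with the following property. Let $I,I'$ be disjoint sets of indices with $r_l\le r_i$ for all $l\in I$, $i\in I'$. Let $K\subset\C^{I'}$ be a convex body with $0$ in its interior and $\E\,j_K(g)\le1$. Let $\lambda\ge0$ and $\delta,\varepsilon>0$ satisfy
\begin{equation}\label{e:memory}
|I|\ge C_1\big(1+\varepsilon^2/\delta^2\big).
\end{equation}
Then a Hamiltonian diffeomorphism of $\C^I\times\C^{I'}$ maps the set
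\begin{equation}\label{e:input}
\big\{(\zeta,v)\ \big|\ |\zeta|\le\varepsilon/1000,\quad v\in\lambda K+\varepsilon\mathbb B\big\}
\end{equation}
into $\big(\{0\}\times(\lambda+\delta)K\big)+\frac\varepsilon2\,\mathbb B$.
\end{lemma}

\begin{proof}
If $I'$ is empty, take the identity. Otherwise let $d=|I|$. For $v\in\C^{I'}$ let $\Pi(v)$ be the nearest point of $(\lambda+\delta)K$, and put $e(v)=v-\Pi(v)$. The map $e$ is $1$-Lipschitz, because the nearest point map of a closed convex set satisfies $\langle\Pi(v)-\Pi(v'),e(v)-e(v')\rangle\ge0$.

\medskip
\noindent{\bf Step 1.} \textsf{The errors $e(v)$ form a set of small entropy.}
Let $v=b+\theta$ with $b\in\lambda K$ and $|\theta|\le\varepsilon$, and write $e=e(v)$. Since $b\in(\lambda+\delta)K$, we have $|e|\le\varepsilon$. For every $b'\in K$ the point $b+\delta b'$ lies in $(\lambda+\delta)K$, and therefore $\langle e,b+\delta b'-\Pi(v)\rangle\le0$. As $b-\Pi(v)=e-\theta$, this gives
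$$
\delta\langle e,b'\rangle\le\langle e,\theta\rangle-|e|^2\le\varepsilon^2/4 .
$$
Consequently
$$
e(v)\in\mathcal E:=\varepsilon\mathbb B\cap\frac{\varepsilon^2}{4\delta}K^\circ,\qquad\text{and}\qquad w(\mathcal E)\le\frac{\varepsilon^2}{4\delta}.
$$
Let $\mathcal N$ be a maximal subset of $\mathcal E$ which contains $0$ and whose points are at mutual distance at least $\varepsilon/100$. Every point of $\mathcal E$ is within $\varepsilon/100$ of $\mathcal N$. By (A), $\log|\mathcal N|\le C\varepsilon^2/\delta^2$.

\medskip
\noindent{\bf Step 2.} \textsf{There are a smooth $2$-Lipschitz map $\chi:\C^{I'}\to[0,\infty)^I$ and a $\sqrt2$-Lipschitz map $\psi:\R^I\to\C^{I'}$ such that}
\begin{equation}\label{e:code}
|\chi(v)|\le2.01\,\varepsilon,\qquad|\psi(\chi(v))-e(v)|\le0.05\,\varepsilon\qquad\forall v\in\lambda K+\varepsilon\mathbb B .
\end{equation}
Put $h=\lfloor d/2\rfloor$. If $C_1$ is large enough, then (\ref{e:memory}) and Step 1 allow us to apply (B) to $\mathcal N$. Let $G:\C^{I'}\to\R^h$ be the resulting map. By (C), the restriction $G|_{\mathcal N}$ extends to a $2$-Lipschitz map $F:\C^{I'}\to\R^h$, and its inverse extends to a $1$-Lipschitz map $F':\R^h\to\C^{I'}$. Note that $F(0)=0$. Comparing a point $e\in\mathcal E$ with a nearby point of $\mathcal N$, we get
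$$
|F(e)|\le2\varepsilon,\qquad |F'(F(e))-e|\le0.03\,\varepsilon .
$$

Identify $\R^I$ with $\R^d$. Let $\iota:\R^h\to[0,\infty)^d$ send $s$ to $(s^+,s^-)$, its coordinatewise positive and negative parts, followed by a zero if $d$ is odd. The map $\iota$ is $1$-Lipschitz and preserves norms. It has the $\sqrt2$-Lipschitz linear left inverse $\iota'(s,s')=s-s'$, which ignores the last coordinate if $d$ is odd. Put $\psi=F'\circ\iota'$, and let $\chi$ be a mollification of $\iota\circ F\circ e$ which differs from it by at most $\varepsilon/100$ everywhere. Mollification preserves the Lipschitz bound and the positivity of the components. Since $0.03+0.01\sqrt2<0.05$, (\ref{e:code}) follows.

\medskip
\noindent{\bf Step 3.} \textsf{Recording the error.}
Let $\gamma=1/20$ and consider the Hamiltonian
$$
H(\zeta,v)=\gamma\sum_{l\in I}r_l^2\,y_l\,\chi_l(v).
$$
Along its flow, $\dot y_l=0$ and $\dot x_l=\gamma\chi_l(v)$ for $l\in I$. Since $\|D\chi\|\le2$ and $r_l\le r_i$ for $l\in I$, $i\in I'$, we also have
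$$
|\dot v|\le2\gamma\,\big|(y_l)_{l\in I}\big| .
$$
In particular the flow is complete.

Start at a point $(\zeta,v)$ of the set (\ref{e:input}). Let $v(t)$ be the second component of its trajectory, and let $(\zeta_1,v_1)$ be its position at time one. Then
\begin{equation}\label{e:back}
|v(t)-v|\le10^{-4}\varepsilon\quad(0\le t\le1),\qquad
\zeta_1=\zeta+\gamma\bar\chi,
\end{equation}
where $\bar\chi=\int_0^1\chi(v(t))\,dt$ lies in $[0,\infty)^I$ and satisfies $|\bar\chi-\chi(v)|\le2\cdot10^{-4}\varepsilon$. By (\ref{e:code}),
\begin{equation}\label{e:reg}
|\zeta_1|\le0.001\,\varepsilon+2.02\,\gamma\,\varepsilon\le0.11\,\varepsilon .
\end{equation}

Because the components of $\bar\chi$ are nonnegative, they can be read from the moduli of the components of $\zeta_1$. Indeed, put $s_l=|\zeta_{1,l}|/\gamma$. The triangle inequality gives $|s_l-\bar\chi_l|\le|\zeta_l|/\gamma$, so $|s-\bar\chi|\le0.02\,\varepsilon$. Together with (\ref{e:code}) this yields
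\begin{equation}\label{e:read}
|\psi(s)-e(v)|\le0.05\,\varepsilon+\sqrt2\cdot0.0202\,\varepsilon\le0.08\,\varepsilon .
\end{equation}

\medskip
\noindent{\bf Step 4.} \textsf{Subtracting the error.}
The map $t\mapsto\psi\big((\sqrt{t_l}/\gamma)_{l\in I}\big)$ is continuous on $[0,\varepsilon^2]^I$. Choose a smooth $\sigma:\R^I\to\C^{I'}$ that is within $0.01\,\varepsilon$ of it on this set. Lemma~\ref{lem:translate}, rewritten in the coordinates $u$, gives a Hamiltonian diffeomorphism sending $(\zeta_1,v_1)$ to a point $(\zeta_2,v_2)$ with
$$
|\zeta_{2,l}|=|\zeta_{1,l}|\quad(l\in I),\qquad v_2=v_1-\sigma\big((|\zeta_{1,l}|^2)_{l\in I}\big).
$$
Since $v=\Pi(v)+e(v)$, the estimates (\ref{e:back}) and (\ref{e:read}) give
$$
|v_2-\Pi(v)|\le(10^{-4}+0.08+0.01)\,\varepsilon .
$$
By (\ref{e:reg}), the point $(\zeta_2,v_2)$ is therefore within $\varepsilon/2$ of $(0,\Pi(v))$.
\end{proof}

\subsection{The iteration}

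Let $K=R^{-1}\overline D$, so that $\E\,j_K(g)\le1$. Put $N_j=n4^{-j}$ and $n_j=\lfloor N_j\rfloor$, and let $M$ be the least $j\ge0$ with $N_j<4C_1$. Then $4^M\le n$, so $M+4\le4L$. Define
$$
\delta=\frac1{M+4},\qquad\rho=\frac{\delta}{2000\sqrt{C_1}},\qquad\varepsilon_j=1000\,\rho\sqrt{N_j}.
$$
Thus $\varepsilon_{j+1}=\varepsilon_j/2$ and $\varepsilon_j^2/\delta^2=N_j/(4C_1)$. Consider the set
$$
\mathcal W_\rho=\Big\{u\ \Big|\ \sum_{i\le k}|u_i|^2\le\rho^2k\ \text{ for }k=1,\dots,n\Big\}.
$$
It is the closure of $\mathcal W(\pi\rho^2r_1^2,\dots,\pi\rho^2r_n^2)$, and $\rho\ge1/(CL)$. So it suffices to map $\mathcal W_\rho$ into $R^{-1}D$.

Let $K_j=K\cap\C^{\{n_j+1,\dots,n\}}$. These sets increase with $j$, and $\E\,j_{K_j}(g)\le1$ by (\ref{e:contr}). For $j=0,\dots,M$ we construct a Hamiltonian diffeomorphism $\Phi_j$ such that for all $u\in\mathcal W_\rho$:
\begin{enumerate}
\item[(a)] the first $n_j$ coordinates of $\Phi_j(u)$ are those of $u$;
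\item[(b)] the remaining coordinates of $\Phi_j(u)$ form a point of $j\delta K_j+\varepsilon_j\mathbb B$.
\end{enumerate}

Take $\Phi_0={\rm id}$. Suppose $\Phi_j$ has been constructed and $j<M$. Let
$$
I=\{n_{j+1}+1,\dots,n_j\},\qquad I'=\{n_j+1,\dots,n\}.
$$
Since $N_j\ge4C_1\ge4$,
$$
|I|\ge\tfrac34N_j-1\ge\tfrac12N_j\ge C_1+\tfrac14N_j=C_1\big(1+\varepsilon_j^2/\delta^2\big).
$$
By (a), the $I$-component of $\Phi_j(u)$ has norm at most $\rho\sqrt{n_j}\le\varepsilon_j/1000$. The $r_i$ are nondecreasing. So Lemma~\ref{lem:step} applies to $K_j$ with $\lambda=j\delta$ and $\varepsilon=\varepsilon_j$. Extend the resulting map by the identity on the first $n_{j+1}$ coordinates, and compose it with $\Phi_j$. This gives $\Phi_{j+1}$.

At the last stage $\varepsilon_M<\delta$, and the first $n_M$ coordinates have norm at most $\varepsilon_M/1000$. Hence
$$
\Phi_M(\mathcal W_\rho)\subset M\delta K+1.001\,\delta\,\mathbb B .
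$$
By (\ref{e:radius}) applied to $K^\circ$, we have $\mathbb B\subset\sqrt{2\pi}\,K$. Therefore $\Phi_M(\mathcal W_\rho)\subset(M+3)\delta K$. Since $(M+3)\delta<1$, this set lies in $R^{-1}D$, and Theorem~\ref{th:gauss} is proved.
\hfill$\Box$

\section{Proof of Theorem~\ref{th:main}}\label{sec:outer}

We return to the standard coordinates. Since $D$ is bounded, $\E\,j_D(Sg)\to\infty$ as $S\to\infty$ in $\Sp(2n)$. So the supremum in (\ref{e:hbar}) is attained. After replacing $D$ by a linear symplectic image, we may assume that it is attained at the identity. Put
$$
\ell=\E\,j_D(g)=\hbar(D)^{-1/2}.
$$
Theorem~\ref{th:gauss} with $r_1=\dots=r_n=1/\ell$ gives the first embedding in (\ref{e:main}). We now prove the second.

\medskip
\noindent{\bf Step 1.} \textsf{After a unitary change of coordinates, there is $k\in\{1,\dots,n\}$ such that the orthogonal projection $D'$ of $\overline D$ to $\C^k=\C^{\{1,\dots,k\}}$ satisfies}
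\begin{equation}\label{e:width}
w(D')\le CL^2k/\ell .
\end{equation}
The norm $j_D$ is Lipschitz, and so it is differentiable almost everywhere. At points of differentiability, $h_D(\nabla j_D(z))\le1$ and $\langle\nabla j_D(z),z\rangle=j_D(z)$. Put $A=\E[\nabla j_D(g)\,g^t]$. Then ${\rm tr}\,A=\ell$. By dominated convergence, for every matrix $X$,
\begin{equation}\label{e:first}
\frac{d}{dt}\Big|_{t=0}\E\,j_D(e^{tX}g)={\rm tr}(A^tX).
\end{equation}

For antisymmetric $X$ the left side of (\ref{e:first}) vanishes, by the rotation invariance of $g$. Hence $A$ is symmetric. If $X$ is symmetric and anticommutes with $J$, then $e^{tX}$ is symplectic, and the left side vanishes by minimality. Now
$$
A=\tfrac12(A-JAJ)+\tfrac12(A+JAJ)
$$
is an orthogonal decomposition, and the second summand is such a matrix $X$. So the second summand is zero, that is, $A$ commutes with $J$.

After a unitary change of coordinates we therefore have $Az=(\alpha_1z_1,\dots,\alpha_nz_n)$ with real $\alpha_1\ge\dots\ge\alpha_n$ and $2\sum\alpha_i=\ell$. Since $\sum_{k\le n}1/k\le L$, there is an index $k$ with
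$$
k\,\alpha_k\ge\ell/(2L).
$$
Apply (E) to the norm $h_D$ and the map $f=\nabla j_D$. This gives $\E\,h_D(Ag)\le CL$. The covariance of $Ag$ dominates $\alpha_k^2$ times the orthogonal projection to $\C^k$. By (\ref{e:contr}) we get $\alpha_k\,w(D')\le CL$, which proves (\ref{e:width}).

\medskip
\noindent{\bf Step 2.} \textsf{A small coisotropic section.}
Let $d=\lfloor k/3\rfloor$ and $m=k-2d\ge k/3$. Put
$$
I_0=\{1,\dots,m\},\qquad I_1=\{m+1,\dots,m+d\},\qquad I_2=\{m+d+1,\dots,k\},
$$
and $f(z)=\big((p_l)_{l\in I_1},(q_l)_{l\in I_2}\big)$. We claim that, after a further unitary change of coordinates in $\C^k$,
\begin{equation}\label{e:section}
z\in D',\ \ f(z)=0\quad\Longrightarrow\quad|z|\le\varrho:=Cw(D')/\sqrt k .
\end{equation}

For $k\le2$ this follows from (\ref{e:radius}). Let $k\ge3$, so that $d\ge k/5$. Let $T_q,T_p\subset\R^k$ be the projections of $D'$ to the $q$-space and to the $p$-space. By (\ref{e:contr}), both $w(T_q)$ and $w(T_p)$ are at most $w(D')$.

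Choose an orthonormal basis of $\R^k$ uniformly at random. Let $F_1$ and $F_2$ be the orthogonal complements of the basis vectors indexed by $I_1$ and by $I_2$, respectively. Each of them is a uniformly distributed subspace of codimension $d$. By (D) and linearity of expectation, some basis satisfies
$$
{\rm diam}(T_p\cap F_1)+{\rm diam}(T_q\cap F_2)\le Cw(D')/\sqrt d .
$$
Using this basis for both $q$ and $p$ is a unitary change of coordinates. Both sections contain $0$, so (\ref{e:section}) follows.

\medskip
\noindent{\bf Step 3.} \textsf{Centering the parallel sections.}
Write $z_{I_0}$ for the $\C^{I_0}$-component of $z$. Let $z,z'\in\overline D$ satisfy $f(z)=f(z')$. By central symmetry, $(z-z')/2$ lies in $\overline D$, and $f$ vanishes there. So (\ref{e:section}) gives $|z_{I_0}-z'_{I_0}|\le2\varrho$.

For each $t\in f(\overline D)$ choose $z^t\in\overline D$ with $f(z^t)=t$. By compactness of $\overline D$, the point $t$ has a neighborhood $U_t$ such that
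$$
|z_{I_0}-z^t_{I_0}|<3\varrho\qquad\text{whenever }z\in\overline D\text{ and }f(z)\in U_t .
$$
Combine the vectors $z^t_{I_0}$ by a smooth partition of unity subordinate to a finite subcover of $f(\overline D)$. Since balls are convex, we obtain a smooth map $\sigma$ with
$$
|z_{I_0}-\sigma(f(z))|<3\varrho\qquad\forall z\in\overline D .
$$
Lemma~\ref{lem:translate} with $I=I_1\cup I_2$ and $I'=I_0$ now gives $D\emb B^{2m}(9\pi\varrho^2)\times\C^{n-m}$. (If $d=0$, no map is needed.) Finally, by (\ref{e:width}) and $k\le3m$,
$$
9\pi\varrho^2\le C\,w(D')^2/k\le CL^4k/\ell^2\le CL^4\,m\,\hbar(D).
$$
Theorem~\ref{th:main} is proved.
\hfill$\Box$

\section{Proofs of the corollaries and Example~\ref{ex:cube}}\label{sec:cor}

\subsection{Proof of Corollary~\ref{cor:EH}}

By \cite{EH}, $c^{\rm EH}_k(P^{2n}(a))=ka$, and $c^{\rm EH}_k(E(a_1,\dots,a_n))$ is the $k$-th smallest of the positive integer multiples of the $a_i$, counted with repetition. These capacities are monotone under $\emb$ on bounded sets, since our Hamiltonian flows can be cut off outside a compact set.

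The first embedding in (\ref{e:main}) gives the lower bound in (\ref{e:EH}), in fact for all $k\ge1$. Let $b=CL^4m\hbar(D)$ be as in the second embedding. The image of $D$ is bounded, so it lies in an ellipsoid with $m$ factors equal to $2b$ and the others large. Hence, for $k\ge n$,
$$
c_k^{\rm EH}(D)\le2b\lceil k/m\rceil\le4bk/m,
$$
which is the upper bound.

Recall that $c_{\rm L}(D)$ is the supremum, over Lagrangian tori in $D$, of the infimum of the positive symplectic areas of discs with boundary on the torus. For $a'<a$ the cube $P^{2n}(a)$ contains the product of $n$ circles of area $a'$, and all discs on this torus have area in $a'\mathbb Z$. So $c_{\rm L}(D)\ge\hbar(D)/(CL^2)$, and the last inequality in (\ref{e:EH}) follows.

\subsection{Proof of Corollary~\ref{cor:prod}}

We have $j_{\Delta\times\Lambda}(q,p)=\max\{j_\Delta(q),j_\Lambda(p)\}$. Given $T$, rescale it so that the two factors in the definition of $\mu$ are equal, and take $S={\rm diag}(T,(T^{-1})^t)$. Bounding the maximum by the sum gives $\hbar(\Delta\times\Lambda)\ge1/(4\mu)$.

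Conversely, let $S\in\Sp(2n)$. Let $S_1$ and $S_2$ be the blocks formed by its first and last $n$ rows, and put $\Sigma_i=S_iS_i^t$. Since $S_1JS_2^t=\pm{\rm id}$, we have $\langle x,y\rangle\le|S_1^tx|\,|S_2^ty|$ for all $x,y\in\R^n$. Taking $x=\Sigma_1^{-1}y$ gives $\Sigma_2\ge\Sigma_1^{-1}$. With $T=\Sigma_1^{1/2}$, (\ref{e:contr}) yields
$$
\big(\E\,j_{\Delta\times\Lambda}(Sg)\big)^2\ge\E\,j_\Delta(S_1g)\cdot\E\,j_\Lambda(S_2g)\ge\E\,j_\Delta(Tg)\cdot\E\,j_\Lambda(T^{-1}g)\ge\mu .
$$

\subsection{Proof of Corollary~\ref{cor:measure}}

Let $D$ be the given domain, and let $D_0$ be the intersection of $D\cap(-D)$ with a large open ball centered at $0$. Then $D_0$ is a symmetric bounded convex domain of Gaussian measure at least $2/3$. By Borell's lemma \cite[Appendix III]{MS}, the probability that $j_{D_0}(g)>t$ is at most $2^{-t/2}$ for $t>1$. Hence $\E\,j_{D_0}(g)\le C$. Now apply Theorem~\ref{th:gauss} with all $r_i=1/C$.

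\subsection{Proof of Corollary~\ref{cor:poly}}

Let $S$ attain the supremum in (\ref{e:hbar}), and let $T$ be given by (F) for $\overline D$. Urysohn's inequality says that $\Vol(K)^{1/N}\le Cw(K)/N$ for convex bodies $K\subset\R^N$. Applied to $T^{-1}\overline D$, it gives
$$
|\det T|\ge\Vol(D)/(CL)^{2n}.
$$
With $g,g'$ independent, put $\xi=\frac12\big(\sqrt{\hbar(D)}\,Sg+Tg'\big)$. Then $\E\,j_D(\xi)\le1$, and the covariance of $\xi$ is
$$
\Sigma=\tfrac14\big(\hbar(D)\,SS^t+TT^t\big).
$$
Write $\Sigma=S'R^2S'^{\,t}$ with $S'\in\Sp(2n)$ and $R$ as in Theorem~\ref{th:gauss}.

The ellipsoid $S'R\,\mathbb B$ contains $\frac12\sqrt{\hbar(D)}\,S\,\mathbb B$, so linear nonsqueezing gives $r_1^2\ge\hbar(D)/4$. Also $r_1^2\cdots r_n^2=\sqrt{\det\Sigma}\ge4^{-n}|\det T|$. Theorem~\ref{th:gauss}, applied to $S'^{-1}D$, gives the required polydisc.

\subsection{Proof of Example~\ref{ex:cube}}

Taking $S={\rm id}$ in (\ref{e:hbar}) and using $\E\max_{i\le2n}|g_i|\le C\sqrt L$, we get $\hbar(OQ)\ge1/(CL)$.

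Conversely, let $S\in\Sp(2n)$, $\xi=O^{-1}Sg$ and $\ell=\E\,j_Q(\xi)$. Let $\tau_i$ be the conditional standard deviation of $\xi_i$ given $\xi_1,\dots,\xi_{i-1}$. Then $\prod\tau_i=|\det(O^{-1}S)|=1$. Put $\varphi(t)=\mathbb P(|g_1|\le t)$. Among intervals of a given length, the one centered at the mean has the largest Gaussian measure. So Markov's inequality and successive conditioning give
$$
\tfrac12\le\mathbb P\big(j_Q(\xi)\le2\ell\big)\le\prod_{i=1}^{2n}\varphi(2\ell/\tau_i)\le\varphi(2\ell)^{2n}.
$$
The last step uses the concavity of $s\mapsto\log\varphi(e^s)$, which holds because $\log|g_1|$ has a log-concave density. It follows that $\ell\ge\sqrt L/C$, and so $\hbar(OQ)\le C/L$. The bounds on $c_k^{\rm EH}(OQ)$ now follow from Corollary~\ref{cor:EH}.

\section{On a coisotropic analogue of Viterbo's conjecture}\label{sec:vit}

The estimates above hold only up to constants or logarithms. We close by noting that the sharp inequality proposed in the last section of \cite{JL} also has to be weakened. Let $c_{\rm LR}$ be the coisotropic Hofer-Zehnder capacity, let $\R^{n,n-1}=\{p_n=0\}$, and let $D^\pm=D\cap\{\pm p_n\ge0\}$. The proposal is that convex domains meeting this hyperplane satisfy
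\begin{equation}\label{e:JL}
c_{\rm LR}(D,D\cap\R^{n,n-1})^n\le n!\,\min\{\Vol(D^+),\Vol(D^-)\}.
\end{equation}
For $n\ge3$ this fails, as an easy consequence of \cite{HKO}.

Indeed, by \cite{HKO} and approximation there is a smooth convex domain $K\subset\R^4$ containing $0$ whose least action $a$ of a closed characteristic satisfies $a^2>2\Vol(K)$. On $\C^2\times\C^{n-3}\times\C$ put
$$
H(z,z',z_n)=j_K(z)^2+\frac{\pi|z'|^2}{a}+\frac{\pi|z_n|^2}{2a},\qquad D=\{H<1\}.
$$
Since $n!\,\Vol(D)=\int e^{-H}$, we have $n!\,\Vol(D^\pm)=2\Vol(K)\,a^{n-2}<a^n$.

By the representation formula of \cite{JL}, $c_{\rm LR}(D,D\cap\R^{n,n-1})$ is the least positive action of a leafwise chord on $\partial D$. Such a chord is a trajectory of $H$ along which $(z,z')$ closes up and $z_n$ starts and ends on the real axis. Its action equals its duration. If $(z,z')\ne0$, the duration is at least $a$. Otherwise $z_n$ makes at least half a turn, which takes time $a$. Hence $c_{\rm LR}(D,D\cap\R^{n,n-1})\ge a$, contradicting (\ref{e:JL}).

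\end{document}
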